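\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\def\cT{{\mathcal T}}
\def\cO{{\mathcal O}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cG{{\mathcal G}}
\def\cV{{\mathcal V}}
\def\bA{{\mathbb A}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\rH{{\mathrm H}}
\def\Pic{\mathrm{Pic}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\Pf{\mathrm{Pf}}
\def\adj{\mathrm{adj}}
\def\dv{\mathrm{div}}
\def\tZ{\widetilde{Z}}

\title[Universal torsors and retract rationality]{Universal torsors over cubic surfaces and retract rationality}
\author{Claude}
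\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a smooth cubic surface in characteristic zero whose Galois group preserves a triple of roots with sum zero. We prove that universal torsors over $S$ with a rational point are retract rational. The hypothesis allows Picard rank one and arbitrary geometric moduli. We also extend the theorem of Tschinkel and Zhang, on rationality of universal torsors over quartic del Pezzo surfaces, to all fields.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Consider a universal torsor $\cT\to S$ over a del Pezzo surface, defined over a field $k$, and suppose that $\cT(k)\neq\varnothing$. Colliot-Th\'el\`ene and Sansuc asked whether $\cT$ is $k$-rational \cite[Section 2.8]{CTS}. In characteristic zero, Tschinkel and Zhang proved this in degree 4 \cite[Theorem 1.1]{TZ}. Scavia, Tschinkel, and Zhang then showed that in degrees 2 and 1 the torsor need not even be retract rational \cite[Corollary 1.5]{STZ}. This leaves cubic surfaces of Picard rank one.

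Let $H$ be the hyperplane class of a smooth cubic surface $S$. A {\em root} is a class $\alpha\in\Pic(\bar S)$ with $\alpha\cdot H=0$ and $\alpha^2=-2$. We consider

\medskip
\noindent
{\bf Condition (A).} There is a Galois-stable set of roots $\{\alpha_1,\alpha_2,\alpha_3\}$ with
$$
\alpha_1+\alpha_2+\alpha_3=0.
$$

\begin{theo}[Section~\ref{sect:retract}]
\label{thm:cubic}
Let $S$ be a smooth cubic surface over a field $k$ of characteristic zero, satisfying Condition {\bf (A)}. Then every universal torsor over $S$ with a $k$-point is retract rational over $k$.
\end{theo}

Condition {\bf (A)} concerns only the Galois action, and places no restriction on the geometric isomorphism class of $S$.
\begin{itemize}
\item The stabilizer of the triple in $W(\mathsf E_6)$ has order 216. It contains $\mathfrak C_3\times\mathfrak S_3\times\mathfrak S_3\subset W(\mathsf A_2)^3$, so surfaces with this Galois group have Picard rank one. They exist over $\bQ$, by \cite{EJ15}.
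\item The condition holds for all smooth surfaces
$$
N_{A/k}(\ell)=c\,N_{B/k}(m),
$$
where $A,B$ are cyclic cubic \'etale $k$-algebras and $\ell,m$ are linear forms in four variables over $A$ and $B$ (Example~\ref{exam:norm}). Over $\bar k$, every smooth cubic surface has such an equation.
\item If $\rH^1(k,\Pic(\bar S))$ has an element of order 3, then the Galois action factors through $W(\mathsf A_2)^3$, see \cite{SD}, \cite{EJ12}. Thus {\bf (A)} holds over an extension of degree at most 2.
\end{itemize}

Retract rationality suffices for the usual applications:

\begin{coro}[Section~\ref{sect:arithm}]
\label{coro:arithm}
Let $S$ be as in Theorem~\ref{thm:cubic}.
\begin{enumerate}
\item For every field $K/k$, two points of $S(K)$ are $R$-equivalent if and only if they are rationally equivalent.
\item If $k$ is finitely generated over $\bQ$, then $S(k)/R$ is finite.
\item If $k$ is a number field, then every universal torsor over $S$ with a $k$-point satisfies weak approximation.
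\end{enumerate}
\end{coro}

In degree 4, we remove the hypothesis on the field from \cite[Theorem 1.1]{TZ}:

\begin{theo}[Section~\ref{sect:quartic}]
\label{thm:quartic}
Over an arbitrary field $k$, every universal torsor with a $k$-point over a smooth quartic del Pezzo surface is $k$-rational.
\end{theo}

The birational map is the tangential projection introduced in \cite{TZ}, where the center is a general point. We show directly that it is birational at {\em every} point of the torsor, in every characteristic. This covers finite and imperfect fields.

The proof of Theorem~\ref{thm:cubic} has three steps.
\begin{itemize}
\item For any cubic surface with a point, the torsor induced by $\cT$ on the Hilbert scheme $S^{[4]}$ is retract rational (Section~\ref{sect:hilb}). This rests on results of Bloch \cite{Bloch} and Colliot-Th\'el\`ene \cite{CT83} on $K_2$, and on Coray's method of moving zero-cycles along curves \cite{Coray}, \cite{CT20}.
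\item Alexeev and Schreieder \cite[Section 4]{AS} pass from a point of degree 4 to a rational point by means of a net of quadrics with four double base points. We use their construction in families.
\item Under Condition {\bf (A)}, this construction has a rational section (Section~\ref{sect:nets}). This is the main new geometric input. The section is built from the determinantal representations of $S$ attached to $\alpha_1,\alpha_2,\alpha_3$.
\end{itemize}

We do not settle the question of Colliot-Th\'el\`ene and Sansuc in degree 3. Retract rationality for an arbitrary Galois action remains open, and so does rationality, or stable rationality, under Condition {\bf (A)}.

\section{Generalities}
\label{sect:back}

Except in Section~\ref{sect:quartic}, $k$ has characteristic zero, $S\subset\bP^3$ is a smooth cubic surface over $k$, and $o\in S(k)$ is a fixed point. We write $T$ for the N\'eron--Severi torus of $S$, and $h$ for the zero-cycle cut out by a fixed general $k$-line. The letter $K$ denotes a field containing $k$.

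\subsection*{Parametrized points}
Let $Y$ be a $k$-variety. We call $y\in Y(K)$ {\em parametrized} if it is the image of a $K$-point under a $k$-morphism $U\to Y$, with $U$ open in an affine space over $k$. An integral variety is retract rational if and only if its generic point is parametrized.

Points defined over $k$ are parametrized, and so are images and pairs of parametrized points. Moreover, let $Y'$ be an open subset of a vector bundle over an open subset of $Y$. By local triviality, a point of $Y'(K)$ is parametrized as soon as its image in $Y(K)$ is.

The next lemma is a variant of an observation of Banecki \cite[Proposition 3.1]{Ban}.

\begin{lemm}
\label{lemm:special}
Let $K/k$ be finitely generated and $y\in Y(K[[t]])$. If the induced $K((t))$-point is parametrized, then so is $y(0)\in Y(K)$.
\end{lemm}

\begin{proof}
Write $K$ as the function field of a hypersurface in $\bA^d_k$, and let $R$ be the local ring of $\bA^d_k$ at the generic point of this hypersurface. The completion of $R$ is $k$-isomorphic to $K[[t]]$, compatibly with residue fields. So the fraction field $F$ of $R$ is dense in $K((t))$.

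Let $y=\psi(p)$, with $\psi:U\to Y$ as above and $p\in U(K((t)))$. If $p'\in U(F)$ is close enough to $p$, then $\psi(p')$ lies in $Y(R)$ and reduces to $y(0)$. This $R$-point extends to a morphism from an open subset of $\bA^d_k$ containing the generic point of the hypersurface.
\end{proof}

\subsection*{Framed cycles}
We use the following form of the local description of torsors in \cite[Section 2.3]{CTS}. Let $c$ be a zero-cycle of degree $n$ on $S_{\bar K}$, and $\Sigma$ a finite set containing $o$ and the support of $c$. A {\em framing} of $c$ is a homomorphism $\tau$ from the group of divisors on $S_{\bar K}$ disjoint from $\Sigma$ to $\bar K^\times$, such that
$$
\tau(\dv(g))=g(c-no)
$$
whenever $\dv(g)$ is disjoint from $\Sigma$. Since divisors can be moved, enlarging $\Sigma$ does not change the set of framings. This set is a principal homogeneous space under
$$
T(\bar K)=\Hom(\Pic(\bar S),\bar K^\times).
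$$
The product of framings of two cycles is a framing of their sum. Thus framed cycles form a group $\tZ(\bar K)$, which we write additively. Let $\tZ(K)$ be the subgroup of Galois invariants.

For $c$ defined over $K$, the framings define a class $\theta(c)\in\rH^1(K,T)$. It is additive in $c$, and vanishes if and only if $c$ lifts to $\tZ(K)$.

Framed subschemes of length $n$ are the points of a $T$-torsor
$$
\cT_n\to S^{[n]},
$$
defined over $k$. Indeed, let $D_1,\dots,D_7$ be divisors on $\bar S$ avoiding $o$ and giving a basis of $\Pic(\bar S)$. The values $\tau(D_i)$ are fiber coordinates over the open set of subschemes avoiding the $D_i$, and the transition functions are norms of units. In particular, up to the sign convention for the type, $\cT_1$ is the universal torsor with trivial fiber over $o$.

Let $\Theta\subset S(k)$ be the image of $\cT_1(k)$. It is Zariski dense, by \cite[Lemma 2.1]{TZ}. Points of $\Theta$ will always carry framings defined over $k$.

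\subsection*{Rational equivalence}
Let $\Gamma\subset S_{\bar K}$ be an integral curve with normalization $\tilde\Gamma$, and $f\in\bar K(\Gamma)^\times$. By Weil reciprocity,
$$
D\mapsto f(D|_{\tilde\Gamma})
$$
is a framing of $\dv(f)$. We denote this framed cycle by $\rho(\Gamma,f)$. For an integral curve and a function over $K$, summing over geometric components gives $\rho(\Gamma,f)\in\tZ(K)$. In particular, $\theta$ factors through rational equivalence.

We need two known results.
\begin{itemize}
\item Since $S_{\bar K}$ is a rational surface, the complex
$$
K_2(\bar K(S))\stackrel{\partial}{\longrightarrow}\bigoplus_\Gamma\bar K(\Gamma)^\times\stackrel{\dv}{\longrightarrow}Z_0(S_{\bar K})
$$
has cohomology groups $K_2(\bar K)$, $\Pic(\bar S)\otimes\bar K^\times$, and $\bZ$. The middle group is represented by constant functions on curves \cite[Section 1]{Bloch}.
\item Since $S$ has a smooth $K$-point, \cite[Theorem B]{CT83} gives
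\begin{equation}
\label{eqn:h90}
\rH^1\big(\Gal(\bar K/K),K_2(\bar K(S))/K_2(\bar K)\big)=0.
\end{equation}
\end{itemize}

\begin{prop}
\label{prop:rho}
Every element of $\tZ(K)$ of degree zero is a sum of elements $\rho(\Gamma,f)$, with $\Gamma$ and $f$ defined over $K$.
\end{prop}

\begin{proof}
First, $\rho\circ\partial=0$. Indeed, $\rho(\partial\{f,g\})$ is a framing of the zero cycle, that is, a homomorphism $\Pic(\bar S)\to\bar K^\times$. Let $D$ be a smooth curve meeting the union of the supports of $\dv(f)$ and $\dv(g)$ transversally. The value at $D$ is the product of the tame symbols of $\{f|_D,g|_D\}$, which is 1 by Weil reciprocity. Such curves generate $\Pic(\bar S)$.

For a constant $\lambda$, the framing $\rho(\Gamma,\lambda)$ is $D\mapsto\lambda^{\Gamma\cdot D}$. The intersection form is unimodular, so $\rho$ induces an isomorphism $\Pic(\bar S)\otimes\bar K^\times\to T(\bar K)$. We obtain an exact sequence of Galois modules
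$$
0\to K_2(\bar K(S))/K_2(\bar K)\to\bigoplus_\Gamma\bar K(\Gamma)^\times\stackrel{\rho}{\longrightarrow}\tZ(\bar K)^{\deg=0}\to0.
$$
Take invariants and apply \eqref{eqn:h90}.
\end{proof}

\section{Quartic del Pezzo surfaces over arbitrary fields}
\label{sect:quartic}

In this section $k$ is any field. For an alternating $5\times5$ matrix $m$, let $\Pf(m)\in k^5$ be the vector of its signed principal $4\times4$ Pfaffians. It vanishes if $m$ has rank at most 2, and spans $\ker(m)$ otherwise. Fix $A=\mathrm{diag}(a_1,\dots,a_5)$, with distinct $a_i$, and put
$$
m'=Am+mA=\big((a_i+a_j)m_{ij}\big).
$$
For $\kappa\ne0$, let $N_\kappa$ be the 6-dimensional space of alternating matrices with $m\kappa=0$.

\begin{lemm}
\label{lemm:cremona}
If all coordinates of $\kappa$ are nonzero, then
$$
\bP(N_\kappa)\dashrightarrow\bP(k\kappa\oplus k^5),\qquad m\mapsto[\Pf(m):\Pf(m')],
$$
is birational.
\end{lemm}

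\begin{proof}
For $\kappa'\neq0$, put $N=\{m\in N_\kappa\mid m'\kappa'=0\}$. Since $m'\kappa'$ is always orthogonal to $\kappa'$, we have $\dim N\ge2$. On $N$,
$$
\Pf(m)=p(m)\kappa,\qquad \Pf(m')=p'(m)\kappa',
$$
for quadratic forms $p,p'$. It suffices to show, for generic $\kappa'$, that $\dim N=2$ and that $p/p'$ has degree one on $\bP(N)$.

The forms $p,p'$ have a common zero. Indeed, choose $v\ne0$ orthogonal to $\kappa,A\kappa,\kappa',A^2\kappa'$. Being orthogonal to $\kappa$, it is not an eigenvector of $A$. So $m=v\wedge Av$ is nonzero, $m'=v\wedge A^2v$, and $m$ is the required zero in $N$.

It remains to find one $\kappa'$ such that $\dim N=2$ and $p,p'$ are linearly independent, as these conditions are open. Take $\kappa'=A^2\kappa$. The vectors $A^i\kappa$, $0\le i\le4$, form a basis. Put $\mu_{ij}=m(A^i\kappa,A^j\kappa)$, so that $\mu_{0j}=0$ on $N_\kappa$. The equations of $N$ are
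$$
\mu_{12}=\mu_{13}=\mu_{24}=0,\qquad \mu_{34}=c\,\mu_{23},
$$
with a constant $c$ depending on $A$. Hence $\mu_{14},\mu_{23}$ are coordinates on $N$. Computing the Pfaffians of $m$ and $m'$ on the basis vectors with indices $1,2,3,4$ and $0,1,3,4$, respectively, we find, up to nonzero factors,
$$
p=\mu_{14}\mu_{23},\qquad p'=\mu_{14}(\mu_{14}+\mu_{23}).
$$
These are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quartic}]
Let $S$ be the surface, $\cT$ the torsor, and $u\in\cT(k)$. The 16 lines of $S$ are defined over a separable closure of $k$ \cite{Coombes}. The preimage of each line is the divisor of a semi-invariant function on $\cT$, unique up to a scalar. The span $V$ of these functions descends to $k$, and so does the subspace $V_u$ of those vanishing to order at least 2 at $u$.

The subgroup $\bG_m$ of the N\'eron--Severi torus defined by the anticanonical degree acts on $V$ by scalars, and $\cT$ is birational to $(\cT/\bG_m)\times\bG_m$. It suffices to show that $V_u$ defines a birational map $\cT/\bG_m\dashrightarrow\bP^7$. For this we may assume $k=\bar k$.

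Choose a line not containing the image of $u$, with function $q$, normalized by $q(u)=1$. Contracting it gives a quintic del Pezzo surface with a marked point. The open subset $\{q\ne0\}/\bG_m\simeq\{q=1\}$ is the universal torsor of the quintic surface, restricted to the complement of that point.

The torsor of the quintic surface consists of the matrices $l=(\det(v_i,v_j))$, where $v_1,\dots,v_5\in k^2$ are nonzero and no three are proportional \cite{Sko}. The $l_{ij}$ are ten of our 16 functions. The marked point lies on no line, so it is represented by $l_{ij}=a_i-a_j$, with distinct $a_i$.

The remaining five functions are the equations of the five conics through the marked point. They are the coordinates of $\Pf(l')$. Indeed, these coordinates have the correct weights, and they vanish at the marked point, where $l'_{ij}=a_i^2-a_j^2$. They are not multiples of the Pl\"ucker relations, since
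$$
(a_1+a_2)(a_3+a_4)-(a_1+a_3)(a_2+a_4)=(a_1-a_4)(a_3-a_2)\ne0,
$$
and similarly for the other indices.

The functions $q,l_{ij}$ define an immersion of the 8-dimensional variety $\cT$ at $u$, so $\dim V_u=8$. Let $l_0$ be the matrix of $u$. Consider
$$
\pi:l\mapsto[\Pf(l-l_0):\Pf((l-l_0)')]\in\bP(\ker(l_0)\oplus k^5)=\bP^7.
$$
The first component lies in $\ker(l_0)$ because $\ker(l)\cap\ker(l_0)\ne0$. Since $\Pf(l)=0$, the coordinates of $\pi$ are linear combinations of $1$, the $l_{ij}$, and the coordinates of $\Pf(l')$. They vanish to order 2 at $l_0$, so they belong to $V_u$.

Let $\kappa$ be the generic point of $\bP(\ker(l_0))$. Its coordinates are nonzero, since any four of the $v_i$ span $k^2$. The fiber of $l\mapsto[\Pf(l-l_0)]$ over $\kappa$ is an open subset of the affine quadric cone of matrices of rank at most 2 in $N_\kappa$. This cone is smooth at $l_0$, so $l\mapsto[l-l_0]$ maps it birationally to $\bP(N_\kappa)$. By Lemma~\ref{lemm:cremona}, $\pi$ is birational. In particular, its coordinates span $V_u$.
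\end{proof}

\section{Torsors over Hilbert schemes}
\label{sect:hilb}

We return to the notation of Section~\ref{sect:back}. Condition {\bf (A)} is not needed in this section.

\subsection*{Complete intersections}
Fix $e\ge1$ with $e\theta(h)=0$. In this subsection, a {\em form} is a nonzero section of $\cO_S(m)$, with $m$ a positive multiple of $e$.

Pairs of forms $(a,b)$ of degrees $m,n$ without a common component are the points of an open subset of an affine space, with complement of codimension at least 2. Geometrically, such a variety has trivial Picard group and only constant units. So every $T$-torsor over it comes from $k$, and every morphism from it to $T$ is constant.

We apply this to the pullback of $\cT_{3mn}$ under $(a,b)\mapsto\{a=b=0\}$. Its class is $mn\theta(h)=0$, so it has a section, unique up to $T(k)$. We obtain framed subschemes
$$
\langle a,b\rangle\in\cT_{3mn}(K),
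$$
which are parametrized by construction. The following identities hold in $\tZ(K)/T(k)$, whenever the terms are defined:
\begin{gather}
\label{eqn:symb}
\langle a,b\rangle=\langle b,a\rangle=\langle a,b+ca\rangle,\qquad \langle a,bb'\rangle=\langle a,b\rangle+\langle a,b'\rangle,\\
\label{eqn:symbrho}
\langle a,b\rangle-\langle a,b'\rangle=\sum_\Gamma \mathrm{ord}_\Gamma(a)\,\rho(\Gamma,b/b'),\quad\text{if }\deg b=\deg b'.
\end{gather}
In each case, both sides are framings of the same cycle, depending algebraically on the coefficients. For the right side of \eqref{eqn:symbrho}, note that its value at a curve $D$ is the norm of $b/b'$ on $D\cap\{a=0\}$. The ratio of the two sides is therefore a morphism to $T$ from a variety of the above kind, and is constant.

\begin{lemm}
\label{lemm:generate}
The group $\tZ(K)$ is generated by $T(k)$, the point $o$, and those $\langle a,b\rangle$ for which $\{a=b=0\}$ is reduced.
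\end{lemm}

\begin{proof}
Let $R$ be the subgroup generated by these elements. Given $\Gamma$ and $f$ over $K$, choose a form $a$ vanishing to order one along $\Gamma$. Choose a quotient of forms $b/b'$ restricting to $f$ on $\Gamma$ and to 1 on the other components of $\{a=0\}$. By \eqref{eqn:symbrho} and Proposition~\ref{prop:rho}, it suffices to show that every $\langle a,b\rangle$ lies in $R$. We will use that sections of $\cO(m)$ on a curve cut out by a form lift to $S$, because $\rH^1(S,\cO(j))=0$ for all $j$.

Suppose first that $C=\{a=0\}$ is smooth. Write $\dv(b|_C)=\sum P_j$ as a sum of closed points, with repetitions. Choose forms $b_j$ of large degree cutting out reduced divisors $P_j+R_j$ on $C$, with the $R_j$ pairwise disjoint. On $C$ we have $\prod b_j=bb'$, for a form $b'$ with reduced divisor $\sum R_j$. By \eqref{eqn:symb}, $\langle a,b\rangle\in R$.

In general, let $\Sigma$ be the set of common singular points of the curves $\{a=0\}$ and $\{b=0\}$. Let $\nu(a,b)$ be the length of the part of $\{a=b=0\}$ supported on $\Sigma$. We use induction on $\nu$.

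Replace $a$ by $ca+c'b$, with $c,c'$ general forms of large degree. This preserves $\Sigma$ and $\nu$, and changes $\langle a,b\rangle$ by $\langle c,b\rangle\in R$. By Bertini's theorem, the singular locus of $\{a=0\}$ is now $\Sigma$. Do the same for $b$. If $\Sigma=\varnothing$, we are done.

Otherwise, fix a closed point $P\in\Sigma$, and a general form $t$ of large degree vanishing at $P$. The curve $C=\{t=0\}$ is smooth and avoids $\Sigma\setminus P$. By symmetry, we may assume that $\mathrm{ord}_P(a|_C)\le\mathrm{ord}_P(b|_C)$. Let $c$ be a general form of large degree vanishing on the part of $\dv(a|_C)$ away from $P$; it has no zeros on $\Sigma$. Then $cb/a$ is regular on $C$, so that
$$
cb=c'a+tb'
$$
for some forms $c',b'$. Modulo $T(k)$,
$$
\langle a,b\rangle=\langle a,t\rangle+\langle a,b'\rangle-\langle a,c\rangle.
$$
We have $\nu(a,t)=\nu(a,c)=0$. The intersection number of $a$ and $b'$ equals that of $a$ and $b$ at the points of $\Sigma\setminus P$, and is smaller at $P$. Hence $\nu(a,b')<\nu(a,b)$.
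\end{proof}

\subsection*{Cancellation}
Let $X$ be $S$ or a blowup of $S$ in $k$-points, and $\cL$ a line bundle on $X$. We identify finite subschemes of $X$ avoiding the exceptional curves with their images in $S$. A pair $(a,w)$ of disjoint reduced finite subschemes of $S_K$ is {\em balanced} if, for some such $X$ and $\cL$, it lies on a smooth geometrically connected curve $C\in|\cL_K|$ with
\begin{equation}
\label{eqn:balanced}
\rH^1(C,\cO_C(a))=0,\qquad \rH^1(C,\cL|_C(-a-2w))=0.
\end{equation}

For an effective divisor $y$ on $C$, there is an exact sequence
$$
0\to\cO_X\to\cL\otimes\cI_y\to\cL|_C(-y)\to0.
$$
If $\rH^1(C,\cL|_C(-y))=0$, then $\cL\otimes\cI_y$ has no higher cohomology. The spaces $\rH^0(X,\cL\otimes\cI_y)$ then form a vector bundle near $y$ in the Hilbert scheme. It follows that, for fixed $X$ and $\cL$, being balanced is an open condition. Since $K$ is infinite, it can be checked over $\bar K$.

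\begin{lemm}
\label{lemm:cancel}
Let $a,w$ be framed subschemes over $K$ forming a balanced pair. If $a+w$ and $w$ are parametrized, then so is $a$.
\end{lemm}

\begin{proof}
Let $y_1,y_2$ be disjoint parametrized framed subschemes of $C$, with
$$
\rH^1(C,\cL|_C(-y_1-y_2))=\rH^1(C,\cO_C(y_1-y_2))=0.
$$
Let $f$ be a nonzero function in $\rH^0(C,\cO_C(y_1-y_2))$. We claim that
$$
y_3=y_1-y_2+\rho(C,f)
$$
is parametrized, provided that all three subschemes avoid the exceptional curves. By the first vanishing, the equation of $C$ is a point of a vector bundle over a neighborhood of $(y_1,y_2)$. By the second, $f$ is a point of a vector bundle over an open subset of the first one. Near this point, $y_3$ varies in a flat family, and its framing
$$
D\mapsto\tau_{y_1}(D)\,\tau_{y_2}(D)^{-1}f(D|_C)
$$
is regular. This proves the claim.

Now take a general $f\in\rH^0(C,\cO_C(a+w))$ and put $y=a+w+\rho(C,f)$. Since $\rH^1(C,\cO_C(a))=0$, the base points of $|a+w|$ lie in $a$. So $y$ avoids $w$ and the exceptional curves. The claim for $(a+w,\varnothing,f)$ shows that $y$ is parametrized. The claim for $(y,w,f^{-1})$ then shows that $a$ is parametrized. In both cases, the vanishing conditions follow from \eqref{eqn:balanced}.
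\end{proof}

\begin{lemm}
\label{lemm:exist}
\
\begin{enumerate}
\item Let $a,w$ be disjoint reduced finite subschemes of $S_K$. There is a $g\ge1$ such that $(a+y_1+\dots+y_g,w)$ is balanced, for general $(y_1,\dots,y_g)\in S_K^g$.
\item For every $n\ge4$, a general pair $(a,p)\in S^{[n]}\times S$ is balanced.
\end{enumerate}
\end{lemm}

\begin{proof}
By openness, it suffices to give one example over an algebraic closure. Let $C\in|\cL|$ be smooth of genus $g$, and put $d=-K_X\cdot C$, so that $\deg\cL|_C=2g-2+d$. A sum of at least $g$ general points of $C$ defines a general line bundle, and a general line bundle of degree at least $g-1$ has no $\rH^1$. For $X=S$ and $\cL=\cO(m)$, we have
$$
d=3m,\qquad g=g_m:=\tfrac32m(m-1)+1.
$$

For (1), take $m$ so large that $3m>\deg a+2\deg w$ and some smooth $C\in|mH|$ contains $a$ and $w$. Choose the $y_i$ general on $C$.

For (2), general $a$ and $p$ on $C$ satisfy \eqref{eqn:balanced} when $g\le n\le g+d-3$. With $\cL=\cO(m)$, $m\ge2$, this covers $g_m\le n\le g_{m+1}-3$. Note that $g_2=4$. The remaining values are $g_m-2$ and $g_m-1$, for $m\ge3$. For these, let $X$ be the blowup of two general $k$-points, a del Pezzo surface of degree 1. Take the big and base point free class $\cL=(m-2)H-2K_X$. It has $g=g_m-2$ and $d=3m-4\ge5$.
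\end{proof}

\begin{theo}
\label{thm:hilb}
Every $z\in\cT_4(K)$ lying over the generic point of $S^{[4]}$ is parametrized. In particular, $\cT_4$ is retract rational.
\end{theo}

\begin{proof}
Let $\cG\subset\tZ(K)$ be the set of reduced framed subschemes $a$, possibly empty, with the following property: there is a reduced framed $w$, disjoint from $a$, such that $w$ and $a+w$ are parametrized. For $a\in\cG$, Lemmas~\ref{lemm:cancel} and \ref{lemm:exist}(1) give a $g$ such that
\begin{equation}
\label{eqn:stable}
a+y_1+\dots+y_g\ \text{ is parametrized, for general }(y_i)\in\Theta^g.
\end{equation}
In particular, $w$ can be chosen to avoid any given finite set. Consequently, for disjoint reduced framed subschemes $a,b$:
\begin{equation}
\label{eqn:twothree}
\text{if two of $a$, $b$, $a+b$ lie in $\cG$, then so does the third.}
\end{equation}
This is clear for $a+b$. If $w$ and $w'$ are chosen for $a+b$ and $b$, disjoint from each other and from $a+b$, then $b+w+w'$ serves for $a$.

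We show that $z\in\cG$. By Lemma~\ref{lemm:generate},
$$
z=\sum_i\epsilon_iW_i,\qquad W_i\in\cG,\quad\epsilon_i=\pm1.
$$
The supports may overlap, and we separate them by linkage. For each closed point $P$ in the support of some $W_i$, put $P^0=P$. Choose inductively nonempty reduced subschemes $P^1,P^2,\dots$ such that each $P^j+P^{j+1}$ is a complete intersection of two forms. By Bertini's theorem, we can make the $P^j$ pairwise disjoint, as both $P$ and $j$ vary. Let $e_{P,j}\in\cG$ be the framed complete intersection with underlying cycle $P^j+P^{j+1}$, and let $\Lambda\subset\tZ(K)$ be the subgroup generated by the $e_{P,j}$.

The cycles $P^j+P^{j+1}$ are linearly independent, so an element of $\Lambda$ is determined by its underlying cycle. For $j-i$ positive and odd, the element
$$
e_{P,i}-e_{P,i+1}+\dots+e_{P,j-1}
$$
has underlying cycle $P^i+P^j$, and lies in $\cG$ by \eqref{eqn:twothree}. A reduced effective element of $\Lambda$ contains, for each $P$, as many $P^j$ with $j$ even as with $j$ odd. It is thus a disjoint sum of the elements just described, and lies in $\cG$.

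Put $W_i^0=W_i$ and
$$
W_i^{j+1}=\sum_{P\in W_i}e_{P,j}-W_i^j.
$$
Then $W_i^j$ has underlying cycle $\sum_{P\in W_i}P^j$, lies in $\cG$ by \eqref{eqn:twothree}, and is congruent to $(-1)^jW_i$ modulo $\Lambda$. Choose distinct $j_i\ge1$ with $(-1)^{j_i}=-\epsilon_i$. The disjoint sum $b=\sum W_i^{j_i}$ lies in $\cG$, and $z+b$ is a reduced effective element of $\Lambda$. Hence $z+b\in\cG$, and $z\in\cG$.

Finally, apply \eqref{eqn:stable} to $z$. Since $z$ is generic and the $y_i$ are general, all pairs $(z+y_1+\dots+y_{j-1},y_j)$ are balanced, by Lemma~\ref{lemm:exist}(2). Lemma~\ref{lemm:cancel} removes the points $y_g,\dots,y_1$ one at a time.
\end{proof}

\section{Nets of quadrics}
\label{sect:nets}

Write $S=\{F=0\}\subset\bP(W)$, with $\dim W=4$. Ideal sheaves are taken on $S$, and we identify $\rH^0(S,\cO(2))$ with the space of quadrics in $\bP(W)$.

\subsection*{From four points to one}
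We put the construction of \cite[Section 4]{AS} in a family, allowing nonreduced subschemes. Consider the open subset of $S^{[4]}$ of local complete intersections $z$ with
\begin{equation}
\label{eqn:open}
\rH^1(S,\cI_z(2))=0,\qquad \rH^0(S,\cI_z^2(2))=0.
\end{equation}
For such $z$, the 6-dimensional space $\rH^0(\cI_z(2))$ embeds into the 8-dimensional space $\rH^0(\cI_z/\cI_z^2(2))$. The linear forms $\lambda$ on the latter that vanish on the former make up a vector bundle of rank 2. Each $\lambda$ defines an $\cO_S$-linear map
$$
\psi_\lambda:\cI_z(2)\to\omega_z=\rH^0(\cO_z)^\vee,\qquad \psi_\lambda(a)(b)=\lambda(ab).
$$
It sends $\rH^0(\cI_z(2))$ into the hyperplane of forms vanishing at $1$.

We impose three open conditions on $(z,\lambda)$.
\begin{enumerate}
\item The map $\psi_\lambda$ is surjective, and sends $\rH^0(\cI_z(2))$ onto this hyperplane. Then $\ker(\psi_\lambda)=\cI_Z(2)$, where $Z\subset S$ has underlying cycle $2z$, and $\rH^0(\cI_Z(2))$ has a basis $Q_1,Q_2,Q_3$.
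\item The scheme $\{Q_1=Q_2=Q_3=0\}\subset\bP^3$ is finite. It then has length 8 and equals $Z$. Hence
$$
F=\ell_1Q_1+\ell_2Q_2+\ell_3Q_3,
$$
for unique linear forms $\ell_j$.
\item The forms $\ell_1,\ell_2,\ell_3$ are linearly independent.
\end{enumerate}
Let $\cV$ be the resulting open subset of the vector bundle. The common zero $x$ of the $\ell_j$ defines a morphism
$$
\varphi:\cV\to S.
$$

Since $S$ is smooth at $x$, the $Q_j$ do not all vanish at $x$. Let $\cK$ be the kernel of $(\ell_j):\cO_S^3\to\cI_x(1)$. It is locally free of rank 2, with $c_1=-H$ and $c_2=h-x$. The section $(Q_j)$ of $\cK(2)$ has zero scheme $Z$. Computing $c_2(\cK(2))$, we get, for $(z,\lambda)\in\cV(K)$,
\begin{equation}
\label{eqn:class}
2z+\varphi(z,\lambda)=3h\quad\text{in }\mathrm{CH}_0(S_K).
\end{equation}

\subsection*{Planes attached to a root}
In this subsection we work over $\bar k$. For a root $\alpha$, each of the classes $H\pm\alpha$ defines a contraction $\bar S\to\bP^2$ of six lines. There is a $3\times3$ matrix $M$ of linear forms with $\det M=F$, of rank 2 at all points of $\bar S$, such that
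$$
\adj(M)=d\cdot r\quad\text{on }\bar S.
$$
Here the entries of the column $d$ form a basis of $\rH^0(H-\alpha)$, and those of the row $r$ form a basis of $\rH^0(H+\alpha)$. The matrix $M$ is unique up to left and right multiplication by invertible constant matrices; see \cite[Section 6]{Beauville}.

For $x,y\in\bar S$, define a linear form $P(x,y)\in W^\vee$ by
$$
P(x,y)(v)=r(x)\,M(v)\,d(y).
$$
It has the following properties.
\begin{itemize}
\item[(P1)] $P(x,y)$ vanishes at $x$ and at $y$. Moreover, $P(x,x)=\mathrm dF_x$, by the formula for the derivative of a determinant.
\item[(P2)] For general $x$, the form $P(x,y)$ is nonzero for all $y$, and $y\mapsto[P(x,y)]$ is the morphism given by $|H-\alpha|$. Indeed, the entries of $r(x)M$ vanish simultaneously only on the fiber of $r$ through $x$. This fiber is $\{x\}$, so they are linearly independent.
\item[(P3)] If $l,l'$ are skew lines contracted by $r$ and by $d$, respectively, then $P=0$ on $l\times l'$. Indeed, the form $P(x,y)$ then vanishes on both lines.
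\end{itemize}

Let $\alpha_1,\alpha_2,\alpha_3$ be roots with sum zero, and $M_i,r_i,d_i,P_i$ the corresponding data. Identify $\wedge^2W^\vee$ with $\wedge^2W$. By (P1), away from the diagonal we have
$$
P_1\wedge P_2=\Delta_3\cdot(x\wedge y).
$$
The diagonal has codimension 2, so $\Delta_3$ extends to a section of
$$
\cO(H-\alpha_3)\boxtimes\cO(H+\alpha_3)
$$
on $\bar S\times\bar S$. Define $\Delta_1$ and $\Delta_2$ by cyclic permutation.

\begin{lemm}
\label{lemm:cubics}
For general $x$, the curve $C_i=\{y\mid\Delta_i(x,y)=0\}$ is a smooth twisted cubic of class $H+\alpha_i$, and $x\notin C_i$.
\end{lemm}

\begin{proof}
Take $i=3$. By (P2), the maps $[P_1(x,\cdot)]$ and $[P_2(x,\cdot)]$ differ, so $\Delta_3\ne0$. Thus
$$
\Delta_3(x,y)=r_3(y)\,B\,d_3(x),
$$
for a nonzero constant matrix $B$.

We show that $B$ is invertible. The class $L=H+\alpha_3$ presents $\bar S$ as the blowup of $p_1,\dots,p_6\in\bP^2$, with exceptional curves $E_j$. The roots $\alpha_1,\alpha_2$ have degree 1 with respect to $L$, and their sum is $2L-\sum E_j$. After renumbering,
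$$
\alpha_1=L-E_1-E_2-E_3,\qquad \alpha_2=L-E_4-E_5-E_6.
$$
Consider the lines $L_{ij}=L-E_i-E_j$ and $G_i=2L-\sum_{j\ne i}E_j$. The map $d_3$ contracts the $G_i$ to six points $q_i$, no three of which are collinear.

The lines $G_1$ and $L_{23}$ are skew, and are contracted by $r_2$ and $d_2$, respectively. By (P3), $\Delta_3$ vanishes on $G_1\times L_{23}$. So $Bq_1$ is either zero or an equation of the line $p_2p_3$. In the same way, each of $Bq_1,\dots,Bq_6$ is zero or an equation of the corresponding line in the list
$$
p_2p_3,\quad p_1p_3,\quad p_1p_2,\quad p_5p_6,\quad p_4p_6,\quad p_4p_5.
$$
At most two of the $Bq_i$ vanish, so $B$ has rank at least 2. Then at most one of them vanishes. The image of $B$ thus contains the three sides of a triangle, and $B$ is invertible. It follows that, for general $x$, the curve $C_3$ is a general member of $|L|$.

On the diagonal, $\Delta_3(x,x)=\mathrm{tr}(B\cdot\adj M_3(x))$ is a nontrivial linear combination of the $2\times2$ minors of $M_3$. These nine quadrics are linearly independent. Indeed, $M_3$ embeds $\bP^3$ into the space $\bP^8$ of matrices, away from the Segre variety $\bP^2\times\bP^2$. The homogeneous coordinate ring of the latter is Cohen--Macaulay of dimension 5, with Hilbert series $(1+4t+t^2)/(1-t)^5$. The five equations of $\bP^3$ form a regular sequence in it, so the minors span a subspace of codimension one in the ten-dimensional space of quadrics. Hence $\Delta_3(x,x)\ne0$, for general $x$.
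\end{proof}

\subsection*{From one point to four}

\begin{prop}
\label{prop:section}
If $S$ satisfies Condition {\bf (A)}, then $\varphi:\cV\to S$ has a rational section over $k$.
\end{prop}

\begin{proof}
Let $K=k(S)$, and let $x\in S(K)$ be the generic point. Let $x^\perp\subset W_K^\vee$ be the space of linear forms vanishing at $x$, with basis $\ell_1,\ell_2,\ell_3$. Over $\bar K$, consider the sections
$$
s_i=\Delta_i(x,\cdot)\,P_i(x,\cdot)\in x^\perp\otimes\rH^0(S_{\bar K},\cO(2)),\qquad i=1,2,3.
$$
Up to a scalar, $s_i$ does not depend on the choice of the determinantal matrices, or on the order of the other two roots. By Condition {\bf (A)}, the span of $s_1,s_2,s_3$ and the subscheme
$$
z=C_1\cap C_2\cap C_3
$$
are defined over $K$. Let $s$ be a general $K$-element of this span, and $Z\subset S_K$ its zero scheme.

{\em The scheme $Z$.} By (P1), $s_i(x)=\Delta_i(x,x)\,\mathrm dF_x\neq0$. So $s(x)\ne0$, and $x\notin Z$.

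Near a point $y\ne x$, the $P_i$ are nowhere vanishing sections of the rank 2 bundle of linear forms vanishing at $x$ and $y$, once the line bundles are trivialized. Rescaling the $P_i$ by units, or changing the frame, multiplies all the $s_i$ by the same unit. We may therefore assume that
$$
P_1=(1,a),\qquad P_2=(1,b),\qquad P_3=(1,0),
$$
for regular functions $a,b$. Then $C_1,C_2,C_3$ have equations $b$, $a$, $b-a$, and
$$
s_1=-b\,(1,a),\qquad s_2=a\,(1,b),\qquad s_3=(b-a)\,(1,0).
$$
Hence $s_1+s_2+s_3=0$ and $\cI_z=(a,b)$. In particular, $z=C_1\cap C_2$ is a local complete intersection, of length
$$
(H+\alpha_1)\cdot(H+\alpha_2)=4.
$$
Write $s=\mu_1s_1+\mu_2s_2$, where $\mu_1\mu_2(\mu_1-\mu_2)\ne0$. Then
$$
s=\big(\mu_2a-\mu_1b,\ (\mu_2-\mu_1)ab\big),\qquad \cI_Z=(\mu_2a-\mu_1b)+\cI_z^2.
$$
So $\cI_z^2\subset\cI_Z\subset\cI_z$, the $\cO_z$-module $\cI_z/\cI_Z$ is invertible, and $Z$ has length 8.

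{\em The net.} Write $s=\sum\ell_j\otimes Q_j$. By (P1), the cubic $\sum\ell_jQ_j$ vanishes on $S$, so it equals $cF$, with $c\in K$. Differentiating at $x$ gives $s(x)=c\,\mathrm dF_x$, whence $c\ne0$. Thus $F$ lies in the ideal $(Q_1,Q_2,Q_3)$, and $Z$ is the complete intersection of these quadrics in $\bP^3$.

{\em The conditions \eqref{eqn:open}.} The first holds since $z$ is a divisor of degree 4 on the twisted cubic $C_1$. A section of $\cI_z^2(2)$ restricts to a section of a line bundle of degree 6 on $C_i$, vanishing on a divisor of degree 8. It therefore vanishes on $C_1\cup C_2\cup C_3$. This curve has degree 9, so the section is zero.

{\em The form $\lambda$.} Since $h^0(\cI_Z(2))=3$, the image of $\rH^0(\cI_z(2))$ in the 4-dimensional space $\rH^0(\cI_z/\cI_Z(2))$ is a hyperplane. Let $\lambda$ be its equation. Then $\ker(\psi_\lambda)\supset\cI_Z(2)$.

Suppose that this inclusion is strict. Over $\bar K$, the kernel then contains $\cI_{Z'}(2)$, for some $Z'\subset Z$ of length 7. By the definition of $\lambda$, some quadric contains $Z'$ but not $Z$. This contradicts the Cayley--Bacharach theorem for the complete intersection $Z$ \cite[Theorem CB7]{EGH}. So $\ker(\psi_\lambda)=\cI_Z(2)$, and $\psi_\lambda$ is surjective, by a count of lengths.

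Therefore $(z,\lambda)\in\cV(K)$ and $\varphi(z,\lambda)=x$.
\end{proof}

\section{Retract rationality}
\label{sect:retract}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Let $o$ be the image of a $k$-point of the torsor, which we then identify with $\cT_1$.

Let $k_1$ be the cubic \'etale algebra defined by the Galois set $\{\alpha_1,\alpha_2,\alpha_3\}$. The stabilizer of $\alpha_i$ permutes the basis of $\Pic(\bar S)$ formed by $H+\alpha_i$ and the six lines contracted by this class. Hence the Weil restriction $T_1=R_{k_1/k}(T_{k_1})$ is a quasi-trivial torus, and is an open subset of an affine space. The composition of the inclusion with the norm,
$$
T\to T_1\stackrel{N}{\longrightarrow}T,
$$
is $g\mapsto g^3$. In particular, $\rH^1(K',T)$ is killed by 3, for every field $K'/k$.

The variety $\cV$ is smooth and irreducible, being a nonempty open subset of a vector bundle over an open subset of $S^{[4]}$. By \eqref{eqn:class}, over its function field,
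$$
\theta(2z+\varphi(z,\lambda))=3\theta(h)=0.
$$
So, over a dense open $\cV'\subset\cV$, the cycles $2z+\varphi(z,\lambda)$ lift to an algebraic family of framed cycles $\xi(z,\lambda)$. This gives a $k$-morphism
\begin{gather*}
\Psi:(\cT_4\times_{S^{[4]}}\cV')\times T_1\to\cT_1,\\
(\tilde z,\lambda,g)\mapsto N(g)\cdot\big(\xi(z,\lambda)-2\tilde z\big).
\end{gather*}

Let $K=k(\cT_1)$, let $u\in\cT_1(K)$ be the generic point, and $x\in S(K)$ its image. By Proposition~\ref{prop:section}, $x$ lifts to a point of $\cV(K)$. Extend this point to
$$
(z_t,\lambda_t)\in\cV(K[[t]]),
$$
so that the induced point over $K'=K((t))$ lies over the generic point of $\cV$. For this, it suffices to deform \'etale coordinates by power series that are algebraically independent over $K$. Put $x_t=\varphi(z_t,\lambda_t)$. By Hensel's lemma, $u$ extends to a point $u_t\in\cT_1(K[[t]])$ over $x_t$.

Over $K'$, we have $2\theta(z_t)=-\theta(x_t)=0$ and $3\theta(z_t)=0$. So $z_t$ lifts to some $\tilde z\in\cT_4(K')$. The points $u_t$ and $\Psi(\tilde z,\lambda_t,1)$ lie in the same fiber, hence
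$$
u_t=g\cdot\Psi(\tilde z,\lambda_t,1),\qquad g\in T(K').
$$
Since $g=g^3g^{-2}$, this can be rewritten as
$$
u_t=\Psi(g\cdot\tilde z,\lambda_t,g).
$$
The point $g\cdot\tilde z$ is parametrized, by Theorem~\ref{thm:hilb}. So is $(g\cdot\tilde z,\lambda_t,g)$, because $\lambda_t$ lies in a vector bundle and $T_1$ is open in an affine space. Thus $u_t$ is parametrized over $K'$. By Lemma~\ref{lemm:special}, the generic point $u$ is parametrized, and $\cT_1$ is retract rational.
\end{proof}

\begin{exam}
\label{exam:norm}
Let $S$ be a smooth surface $N_{A/k}(\ell)=c\,N_{B/k}(m)$, as in the introduction. Over $\bar k$, its equation is $\ell_0\ell_1\ell_2=c\,m_0m_1m_2$. The Galois group acts on the nine lines $\{\ell_i=m_j=0\}$ by translations of $(i,j)\in(\bZ/3)^2$.

For $n\in\bZ/3$, let $D_n$ be the sum of the three skew lines with $i-j=n$. Then $D_n^2=-3$ and $D_n\cdot D_{n+1}=6$. Put
$$
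\alpha_n=\tfrac13(D_n-D_{n+1}).
$$
This class has degree $0$ or $\pm1$ on each of the nine lines. Any other line meets exactly three of the nine, with distinct $i$ and distinct $j$. On these three, $i-j$ is constant or takes all values, so the degree is again an integer. By unimodularity, $\alpha_n\in\Pic(\bar S)$. The $\alpha_n$ are roots with sum zero, permuted by the Galois group. Thus Theorem~\ref{thm:cubic} applies to $S$.
\end{exam}

\section{Arithmetic applications}
\label{sect:arithm}

The deductions below follow \cite[Section 2.8]{CTS}.

\begin{proof}[Proof of Corollary~\ref{coro:arithm}]
Condition {\bf (A)} is preserved by field extensions, so we may assume that $K=k$ and $S(k)\ne\varnothing$. Let $x,y\in S(k)$ satisfy $\theta(x)=\theta(y)$. Both points lift to the universal torsor $\cT$ with trivial fiber over $x$. Choose a smooth compactification $\cT^c$ with a morphism to $S$. It is retract rational, by Theorem~\ref{thm:cubic}, so all of its $k$-points are $R$-equivalent \cite[Theorem 8.5.1 and Proposition 8.6.2]{KS}. Hence $x$ and $y$ are $R$-equivalent.

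Thus the composition
$$
S(k)/R\to\mathrm{CH}_0(S)\stackrel{\theta}{\longrightarrow}\rH^1(k,T)
$$
is injective, which gives (1). Its image is finite when $k$ is finitely generated \cite[Th\'eor\`eme 2.7.3]{CTS}, which gives (2).

For (3), a dense open subset of the torsor is a retract of an open subset of an affine space, so it satisfies weak approximation. Since the torsor is smooth, the local points of this open subset are dense in those of the torsor.
\end{proof}

\begin{thebibliography}{EGH96}

\bibitem[AS26]{AS}
V.~Alexeev and S.~Schreieder.
\newblock Two proofs of the Cassels--Swinnerton-Dyer conjecture for cubic surfaces, 2026.
\newblock {\tt arXiv:2609.15930}.

\bibitem[Ban24]{Ban}
J.~Banecki.
\newblock Retract rational varieties are uniformly retract rational, 2024.
\newblock {\tt arXiv:2411.17892}.

\bibitem[Bea00]{Beauville}
A.~Beauville.
\newblock Determinantal hypersurfaces.
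\newblock {\em Michigan Math. J.}, 48:39--64, 2000.

\bibitem[Blo81]{Bloch}
S.~Bloch.
\newblock On the Chow groups of certain rational surfaces.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 14(1):41--59, 1981.

\bibitem[CT83]{CT83}
J.-L. Colliot-Th\'el\`ene.
\newblock Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces.
\newblock {\em Invent. Math.}, 71(1):1--20, 1983.

\bibitem[CT20]{CT20}
J.-L. Colliot-Th\'el\`ene.
\newblock Z\'ero-cycles sur les surfaces de del Pezzo (Variations sur un th\`eme de Daniel Coray).
\newblock {\em Enseign. Math.}, 66:447--487, 2020.

\bibitem[CTS87]{CTS}
J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc.
\newblock La descente sur les vari\'et\'es rationnelles. II.
\newblock {\em Duke Math. J.}, 54(2):375--492, 1987.

\bibitem[Coo88]{Coombes}
K.~R. Coombes.
\newblock Every rational surface is separably split.
\newblock {\em Comment. Math. Helv.}, 63(2):305--311, 1988.

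\bibitem[Cor76]{Coray}
D.~F. Coray.
\newblock Algebraic points on cubic hypersurfaces.
\newblock {\em Acta Arith.}, 30(3):267--296, 1976.

\bibitem[EGH96]{EGH}
D.~Eisenbud, M.~Green, and J.~Harris.
\newblock Cayley--Bacharach theorems and conjectures.
\newblock {\em Bull. Amer. Math. Soc. (N.S.)}, 33(3):295--324, 1996.

\bibitem[EJ12]{EJ12}
A.-S. Elsenhans and J.~Jahnel.
\newblock On the order three Brauer classes for cubic surfaces.
\newblock {\em Cent. Eur. J. Math.}, 10(3):903--926, 2012.

\bibitem[EJ15]{EJ15}
A.-S. Elsenhans and J.~Jahnel.
\newblock Moduli spaces and the inverse Galois problem for cubic surfaces.
\newblock {\em Trans. Amer. Math. Soc.}, 367(11):7837--7861, 2015.

\bibitem[KS15]{KS}
B.~Kahn and R.~Sujatha.
\newblock Birational geometry and localisation of categories.
\newblock {\em Doc. Math.}, Extra volume: A.~S. Merkurjev's sixtieth birthday, 277--334, 2015.

\bibitem[STZ26]{STZ}
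F.~Scavia, Yu. Tschinkel, and Zh. Zhang.
\newblock Stably irrational universal torsors over geometrically rational surfaces, 2026.
\newblock {\tt arXiv:2612.51127}.

\bibitem[Sko93]{Sko}
A.~N. Skorobogatov.
\newblock On a theorem of Enriques--Swinnerton-Dyer.
\newblock {\em Ann. Fac. Sci. Toulouse Math. (6)}, 2(3):429--440, 1993.

\bibitem[SD93]{SD}
P.~Swinnerton-Dyer.
\newblock The Brauer group of cubic surfaces.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 113(3):449--460, 1993.

\bibitem[TZ26]{TZ}
Yu. Tschinkel and Zh. Zhang.
\newblock Universal torsors over quartic del Pezzo surfaces and stable rationality, 2026.
\newblock {\tt arXiv:2608.20029}.

\end{thebibliography}

\end{document}
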